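\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\vol}{vol}

\title{\bfseries Deterministic Point Location from Linear Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ hyperplanes in $\R^d$, the \emph{point location} problem asks on which side of each hyperplane an unknown point lies. We study it in the linear decision tree model, where a query reveals the sign of one linear form in the point. Counting cells gives a worst-case lower bound of $\Omega(d\log(n/d))$ queries. For arbitrary real hyperplanes, a near-linear dependence on $d$ was known only for randomized trees, through the work of Hopkins, Kane, Lovett, and Moran~\cite{HKLM}.

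We give a \emph{deterministic} linear decision tree of depth
\[
O\bigl(d\,\log d\,\log(n/d)\bigr)
\]
for every arrangement of $n\ge 2d$ real hyperplanes. This determines the worst-case deterministic complexity of the problem up to a factor $O(\log d)$. It also improves the best randomized bounds, which were $O(d\log^2 d\log n)$ with bounded error and $O(d\log^2 d\log n)+d^{1+o(1)}$ with zero error. As a consequence, homogeneous halfspaces can be learned to error $\varepsilon$ under any distribution, with constant confidence, from $O(d\log d\log(1/\varepsilon))$ membership queries.

Our algorithm resembles the online subspace learning of Fox and Woodruff~\cite{FW}, in which every binary search is charged to a quantity that can grow only a few times. We use bounded ratios where they use exact ties, and we replace the isotropic position used in earlier point-location algorithms by the dual solution of an assignment problem.
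\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that we know a set $H\subseteq\R^d$ of $n$ vectors, and that a point $w\in\R^d$ is hidden from us. We identify each $h\in\R^d$ with the linear form $h(w)\coloneqq\langle h,w\rangle$. In the \emph{point location} problem, we must output
\[
\bigl(\sign h(w)\bigr)_{h\in H}\;\in\;\{-,0,+\}^H .
\]
Equivalently, we must find the face containing $w$ in the arrangement of the hyperplanes $h^\perp$. A \emph{linear query} chooses any $a\in\R^d$ and learns $\sign a(w)$. A \emph{linear decision tree} is an adaptive strategy for making such queries, and its \emph{depth} is the largest number of queries that it makes on any input.\footnote{Affine hyperplanes and affine queries are covered by appending a coordinate equal to $1$ to the input. We assume throughout that $d\ge2$, and all logarithms are to base $2$.}

An arrangement can have $(n/d)^{\Omega(d)}$ cells, so depth $\Omega(d\log(n/d))$ is sometimes necessary. Whether this bound can be matched has been studied since Meyer auf der Heide~\cite{MadH} found a tree of polynomial depth for the knapsack problem. Meiser~\cite{Meiser} obtained depth polynomial in $d$ and $\log n$ for all arrangements, and a series of works reduced the dependence on $d$ to nearly quadratic~\cite{CIO,KLM18,ES,EHKS}.

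Two results go below quadratic. Kane, Lovett, and Moran~\cite{KLM19} gave a deterministic tree of depth $O(d\log(dW)\log n)$ when $H$ consists of integer vectors with entries of magnitude at most $W$. For arbitrary real vectors, Hopkins, Kane, Lovett, and Moran~\cite{HKLM} gave a randomized tree of depth $O(d\log^2 d\,\log(n/\delta))$ that errs with probability $\delta$. They also gave a zero-error tree of expected depth
\begin{equation}\label{eq:hklm}
O(d\log^2 d\,\log n)\;+\;d\cdot 2^{O(\sqrt{\log d\,\log\log d})} .
\end{equation}
For arbitrary real vectors, every deterministic bound that we know of is at least quadratic in $d$. It therefore remained open whether a deterministic tree can come within polylogarithmic factors of the counting bound. We show that it can.

\subsection{Results}\label{sec:results}

Our main result holds for all real arrangements, with no assumption on general position or on the size of the coefficients.

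\begin{theorem}[Deterministic point location]\label{thm:main}
Let $d\ge2$ and $n\ge2d$, and let $H\subseteq\R^d$ contain at most $n$ vectors. There is a deterministic linear decision tree that solves point location for $H$ and has depth
\[
O\bigl(d\,\log d\,\log(n/d)\bigr).
\]
\end{theorem}

Theorem~\ref{thm:main} removes the randomness from both bounds of~\cite{HKLM}. It also saves a factor $\log d$ in each of them and removes the second term of~\eqref{eq:hklm}. For integer vectors, it removes the dependence on $W$ from the bound of~\cite{KLM19}, although it uses more general queries.

The upper bound is within a factor $O(\log d)$ of the counting bound for every $n\ge2d$ (see Lemma~\ref{lem:lower}). We do not remove this last factor, and we do not know whether it is necessary.

The only step of our construction that is not efficient is the choice of a small $\varepsilon$-net. Choosing the net at random gives the following result.

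\begin{theorem}[Point location in polynomial time]\label{thm:time}
Suppose in addition that the vectors in $H$ are rational. There is a zero-error randomized algorithm that solves point location for $H$ in expected time polynomial in the encoding length of $H$. Its expected number of linear queries is $O(d\log d\log(n/d))$, independently of the encoding length.
\end{theorem}

We give two applications. The first is a counterpart of the simulation theorem of Fox and Woodruff~\cite[Theorem~3.1]{FW}. For a linear function that takes $R$ distinct values on a set $\mathcal P\subseteq\{0,1\}^d$, they simulate any comparison algorithm using $O((d+R)\log(R+1))$ comparisons. With linear queries we can handle any finite set of real points, and the number of distinct values plays no role.

\begin{corollary}[Sorting by a linear function]\label{cor:sort}
Let $\mathcal P\subseteq\R^d$ be finite with $|\mathcal P|\ge2$. A deterministic linear decision tree of depth $O(d\log d\log|\mathcal P|)$ determines the outcome of every comparison between $\langle p,w\rangle$ and $\langle p',w\rangle$ for $p,p'\in\mathcal P$.
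\end{corollary}

The second application is to active learning. The learner receives unlabeled samples from an unknown distribution on $\R^d$. A \emph{membership query} on any $x\in\R^d$ reveals whether $x$ lies in the unknown homogeneous halfspace $\{x:\langle x,w\rangle\ge0\}$.

\begin{corollary}[Learning halfspaces]\label{cor:learn}
Let $0<\varepsilon,\delta\le1/4$. Under any distribution on $\R^d$, homogeneous halfspaces can be learned to error $\varepsilon$ with probability at least $1-\delta$ using
\[
O\bigl(d\log d\,\bigl(\log(1/\varepsilon)+\log\log(1/\delta)\bigr)\bigr)
\]
membership queries.
\end{corollary}

The previous bound was $O(d\log^2 d\,\log(d/(\varepsilon\delta)))$~\cite{HKLM}.

\subsection{Technical overview}\label{sec:overview}

The tree works in rounds. Each round makes $O(d\log d)$ queries and determines at least half of the signs that are still unknown. To do this, it finds a basis in which most forms $h=\sum_b c_b\,b$ evaluate at $w$ with little cancellation. It then approximates the large terms $c_b\,b(w)$ of most of these forms. The difficulty is that the coefficients $c_b$ and the values $b(w)$ may differ by arbitrarily large factors. We can never afford to measure a ratio unless earlier answers have already confined it to a bounded range.

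\paragraph{Charging the binary searches.}
Our accounting resembles that in the online subspace learning of Fox and Woodruff~\cite[Section~3.1]{FW}, which adapts a method of Cohen-Addad et al.~\cite{CA}. Their algorithm takes vectors one at a time and runs a binary search only when its stored linear relations do not already give the answer. Each search finds either a new value or a tie, and each tie raises the dimension of a subspace. This bounds the number of searches.

For real hyperplanes there may be no useful ties, so we let a \emph{bounded ratio} between two values play the role of a tie. To find such a ratio, we use the fact that a sum of absolute values is a linear form once the signs are known. One query then tells us whether a whole set of terms is negligible. If it is not, a binary search finds a term that is not negligible. A round makes only $O(d)$ binary searches, and each one costs $O(\log d)$ queries.

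\paragraph{A basis with little cancellation.}
Take a sample of $O(d)$ forms from $H$. We would like a basis of maximum volume among the normalized forms $g/g(w)$ of the sample, since Cramer's rule then rules out cancellation on the sample. We find an approximation to it in two steps.

First, we run Gaussian elimination online and choose each pivot by a binary search. This limits the cancellation to a factor $2^{O(d\log d)}$. That factor is too large for inferring signs, but it puts every ratio that matters into a range whose logarithm is polynomial in $d$. Second, we group the sample into classes within which all ratios are known approximately. Each search merges two classes, just as each tie in~\cite{FW} adds a dimension. When no further merge is possible, the interactions between classes are negligible. We can then estimate every relevant volume and exchange basis elements without further queries.

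\paragraph{One sample for all inputs.}
A deterministic tree needs a sample that works for every $w$. The set of forms with large cancellation is defined by a maximum of $d$ terms, and the direct VC-dimension bound for such sets is $O(d\log d)$. This would cost us another logarithm. We avoid it by giving the terms random signs, in the analysis only. The bad forms are then captured, up to a factor two, by a set of the form $\{h:|h(w)|<|h(v)|\}$. These sets have VC-dimension $O(d)$, so a single net of size $O(d)$ suffices.

\paragraph{Inferring the signs.}
It remains to find the large terms of most forms in $H$. We rescale the basis so that each basis element, within a suitable subset, carries the largest coefficient of an equal share of the forms. Such a scaling is given by the dual solution of an assignment problem. We then extract the basis elements with the largest rescaled values, one at a time, until the total of the remaining values drops sharply. If we extract $k$ elements, then we spend $O(k\log d)$ queries and approximate an $\Omega(k/d)$ fraction of the forms.

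The principle of paying $\widetilde O(k)$ queries for a $k/d$ fraction of the forms is due to Hopkins et al.~\cite{HKLM}. They apply it after a general linear change of variables, and they use random sampling to find a subspace on which $w$ is small. Our scaling is diagonal, so the signs of the basis elements stay known and the search needs no randomness.

\subsection{Related work}\label{sec:related}

\paragraph{Point location for real hyperplanes.}
The algorithms of Meiser~\cite{Meiser}, Cardinal, Iacono, and Ooms~\cite{CIO}, Ezra and Sharir~\cite{ES}, and Ezra et al.~\cite{EHKS} locate $w$ in a decomposition of the arrangement of a sample. They then recurse on the hyperplanes that cross the resulting cell. We keep this outer loop and its use of $\varepsilon$-nets~\cite{HW}. Kane, Lovett, and Moran~\cite{KLM18} introduced Forster's isotropic position~\cite{Forster} to the problem, and Hopkins et al.~\cite{HKLM} used it to obtain the bounds above. The latter paper is the closest to ours. Our scaling lemma (Lemma~\ref{lem:balance}) can be viewed as a diagonal version of Forster's theorem for the maximum norm.

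\paragraph{Comparison queries.}
A comparison query asks for the sign of $h(w)-h'(w)$ with $h,h'\in H$. Using the inference dimension of Kane et al.~\cite{KLMZ}, Kane, Lovett, and Moran~\cite{KLM19} showed that comparisons and sign queries give near-optimal trees for $k$-SUM, subset sum, and other problems with small integer coefficients. Cohen-Addad et al.~\cite{CA} studied combinatorial optimization with comparisons between feasible solutions. Fox and Woodruff~\cite{FW} gave polynomial-time algorithms in that model for symmetric submodular minimization and weighted minimum cut.

\paragraph{Classical tools.}
The growth bound in Lemma~\ref{lem:pivot} is the usual analysis of Gaussian elimination with partial pivoting~\cite{Wilkinson}. Bases of locally maximum volume are the barycentric spanners of Awerbuch and Kleinberg~\cite{AK}. We also use Hall's theorem and the duality theory of the assignment problem; see~\cite{Schrijver}.

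\subsection{Organization}\label{sec:organization}

Section~\ref{sec:search} describes the two binary searches that we use. Section~\ref{sec:basis} finds a basis with little cancellation, and Section~\ref{sec:infer} uses this basis to infer signs. Section~\ref{sec:tree} assembles the tree and proves the results stated above. Section~\ref{sec:discussion} lists open questions.

\section{Searching among positive linear forms}\label{sec:search}

At any moment during a round, call $u\in\R^d$ \emph{consistent} if $\sign a(u)=\sign a(w)$ for every query $a$ made so far in that round. The input $w$ is consistent, and so is every positive multiple of a consistent vector. The set of consistent vectors depends only on the queries and their answers, and it can only shrink during the round. Hence a statement about all consistent vectors remains true after further queries.

A linear form is \emph{positive} if it is positive at every consistent vector. The sign of $h$ is \emph{inferred} if it is the same at every consistent vector. In that case, the algorithm knows $\sign h(w)$.

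\begin{lemma}[Finding a heavy term]\label{lem:heavy}
Let $\alpha_1,\ldots,\alpha_k$ be positive forms, where $1\le k\le d$. Using at most $\lceil\log d\rceil$ queries, we can find an index $i$ such that every consistent $u$ satisfies
\[
\alpha_i(u)\;\ge\;\frac1{2d}\sum_{j=1}^k\alpha_j(u).
\]
\end{lemma}

\begin{proof}
Split the forms into two groups whose sizes differ by at most one, and query the difference of the two group sums. Keep the group with the larger sum, breaking a tie arbitrarily, and repeat until one form remains. Each step keeps at least half of the current sum at every consistent vector. There are at most $\lceil\log d\rceil$ steps, and $2^{\lceil\log d\rceil}\le2d$.
\end{proof}

\begin{lemma}[Measuring a ratio]\label{lem:ratio}
Let $\alpha$ and $\beta$ be positive forms, and let $0<\varepsilon\le1$. Suppose that we know numbers $0<p\le p'$ such that $p\le\alpha(u)/\beta(u)\le p'$ for every consistent $u$. Using $O(\log(2+\varepsilon^{-1}\log(p'/p)))$ queries, we can ensure that
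\[
\frac{\alpha(u)}{\beta(u)}\;\le\;(1+\varepsilon)\,\frac{\alpha(u')}{\beta(u')}
\qquad\text{for all consistent }u,u'.
\]
\end{lemma}

\begin{proof}
Since $\log(1+\varepsilon)\ge\varepsilon$, the thresholds $p(1+\varepsilon)^j$ with $j=0,1,\ldots$ reach $p'$ after at most $1+\varepsilon^{-1}\log(p'/p)$ steps. The query $\alpha-p(1+\varepsilon)^j\beta$ compares the ratio with the $j$th threshold. Binary search therefore confines the ratio to the closed interval between two consecutive thresholds.
\end{proof}

When we apply Lemma~\ref{lem:ratio}, we say that we \emph{measure} $\alpha/\beta$ with accuracy $\varepsilon$. A measurement costs $O(\log d)$ queries whenever $1/\varepsilon$ and $\log(p'/p)$ are polynomial in $d$.

\section{Finding a basis with little cancellation}\label{sec:basis}

In this section and the next, $V\subseteq\R^d$ is a known subspace that contains every consistent vector. We regard all forms as forms on $V$, so spans, linear independence, and being nonzero all refer to restrictions to $V$. Different vectors may restrict to the same form, and we still treat them as different members of a list.

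\begin{definition}[Covering]\label{def:cover}
Let $B$ be a linearly independent list of positive forms. Write each $h\in\spn B$ as $h=\sum_{b\in B}c_b(h)\,b$. The \emph{largest term} of $h$ at a consistent vector $u$ is
\[
t_B(h,u)\;\coloneqq\;\max_{b\in B}\,|c_b(h)|\,b(u),
\]
with the value $0$ if $B$ is empty. We say that $B$ \emph{$K$-covers} $h$ at $u$ if $h\in\spn B$ and $t_B(h,u)\le K\,|h(u)|$.
\end{definition}

For a positive form $g\in\spn B$ and a consistent $u$, define
\begin{equation}\label{eq:M}
M_{gb}(u)\;\coloneqq\;\frac{c_b(g)\,b(u)}{g(u)}\qquad\text{for }b\in B .
\end{equation}
These are the coordinates of the form $g/g(u)$ in the basis $(b/b(u))_{b\in B}$, and they sum to $1$. Thus $B$ $K$-covers $g$ at $u$ exactly when $|M_{gb}(u)|\le K$ for all $b\in B$.

\subsection{Online pivoting}

We first obtain a covering with an exponentially large factor.

\begin{lemma}[Covering with an exponential factor]\label{lem:pivot}
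Let $G$ be a list of $s\ge1$ positive forms. Using $O(s\log d)$ queries, we can find a basis $B\subseteq G$ of $\spn G$ that $(2d+1)^s$-covers every member of $G$ at every consistent vector.
\end{lemma}

\begin{proof}
Start with $B$ empty and process the members $g$ of $G$ one at a time. If $g\notin\spn B$, then add $g$ to $B$. Otherwise, apply Lemma~\ref{lem:heavy} to the forms $|c_b(g)|\,b$ with $c_b(g)\ne0$, let $b^*$ be the element that it selects, and replace $b^*$ by $g$. In both cases $B$ remains a basis for the processed forms, and we make $O(\log d)$ queries.

Fix a vector $u$ that is consistent at the end of this procedure, and omit it from the notation. Suppose that before some step, $B$ $K$-covers every processed form, where $K\ge1$. Adding a new basis element does not change the existing coordinates. In a replacement step, the choice of $b^*$ gives
\[
|M_{gb^*}|\;\ge\;\frac1{2d}\sum_{b\in B}|M_{gb}|\;\ge\;\frac1{2d}.
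\]
For an earlier form $h$, the coordinates of $h/h(u)$ in the new normalized basis are
\[
\frac{M_{hb^*}}{M_{gb^*}}\quad\text{on }g,
\qquad\text{and}\qquad
M_{hb}-M_{hb^*}\,\frac{M_{gb}}{M_{gb^*}}\quad\text{on each }b\ne b^*.
\]
Their absolute values are at most $2dK$ and $K+2dK$, respectively. The form $g$ itself is $1$-covered. Hence each step multiplies the covering factor by at most $2d+1$.
\end{proof}

\subsection{Reducing the factor to a constant}

We now improve the basis. We measure only enough ratios to estimate the volumes of the competing bases.

\begin{lemma}[Covering with a constant factor]\label{lem:constant}
Let $G$ be a list of $s\ge1$ positive forms. Using $O(s\log(sd))$ queries, we can find a basis $D\subseteq G$ of $\spn G$ that $3$-covers every member of $G$ at every consistent vector.
\end{lemma}

\begin{proof}
Let $B$ be the basis from Lemma~\ref{lem:pivot}, let $r\coloneqq|B|\le d$, and set
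\[
K\coloneqq(2d+1)^s,\qquad
\theta\coloneqq(10dK)^{-d},\qquad
\varepsilon\coloneqq\frac1{100sd}.
\]
All coordinates $c_b(g)$ and $M_{gb}$ in this proof refer to $B$.

\medskip\noindent\emph{Merging classes.}
We maintain a partition of $G$ into \emph{classes}, starting from singletons. For each $g\in G$ in turn, repeat the following step. Let $\sigma$ be the sum of the forms $|c_b(g)|\,b$ over all $b\in B$ outside the class of $g$, and query $\sigma-\theta g$.
\begin{itemize}[nosep]
\item If $\sigma(w)\le\theta g(w)$, then move on to the next member of $G$.
\item Otherwise, use Lemma~\ref{lem:heavy} to select a nonzero term $|c_b(g)|\,b$ of $\sigma$. At every consistent vector, the ratio $|c_b(g)|\,b/g$ now lies in $[\theta/(2d),K]$. Measure this ratio with accuracy $\varepsilon$, and merge the classes of $g$ and $b$.
\end{itemize}
The first case occurs $s$ times and the second at most $s-1$ times. Since $\log(2dK/\theta)=O(sd\log d)$, each step makes $O(\log(sd))$ queries. We make no further queries.

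Classes only grow, so at the end we have
\begin{equation}\label{eq:cross}
|M_{gb}(u)|\le\theta\qquad\text{whenever $g$ and $b$ lie in different classes and $u$ is consistent.}
\end{equation}
Moreover, the measured pairs form a spanning tree of each class. Let $u$ and $u'$ be consistent. Following paths in these trees shows that each class $C$ has a number $\lambda_C>0$ such that
\begin{equation}\label{eq:within}
\rho_g\;\coloneqq\;\frac{g(u')}{\lambda_C\,g(u)}\;\in\;\bigl[(1+\varepsilon)^{-s},\,(1+\varepsilon)^{s}\bigr]
\qquad\text{for all }g\in C .
\end{equation}

\medskip\noindent\emph{Estimating volumes.}
For a sublist $E\subseteq G$ with $|E|=r$, define
\[
\vol_E(u)\;\coloneqq\;\bigl|\det\bigl(M_{gb}(u)\bigr)_{g\in E,\,b\in B}\bigr| .
\]
Define $\vol^\circ_E(u)$ in the same way after replacing by zero every entry whose row and column lie in different classes. All entries have absolute value at most $K$. Expanding the determinant over permutations and using~\eqref{eq:cross} gives
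\[
\bigl|\vol_E(u)-\vol^\circ_E(u)\bigr|\;\le\;r!\,\theta K^{r-1}\;\le\;10^{-d}\;\le\;0.01 .
\]
If $g$ and $b$ lie in the same class, then the factor $\lambda_C$ cancels and $M_{gb}(u')=M_{gb}(u)\,\rho_b/\rho_g$. Thus the truncated matrices for $u$ and $u'$ differ by a scaling of rows and columns. By~\eqref{eq:within}, $\vol^\circ_E(u)$ and $\vol^\circ_E(u')$ differ by a factor of at most $(1+\varepsilon)^{2sd}\le e^{0.02}<1.03$. Combining these estimates, we obtain
\begin{equation}\label{eq:volumes}
\vol_E(u)\;\le\;1.03\,\vol_E(u')+0.03
\qquad\text{for all consistent }u,u' .
\end{equation}

\medskip\noindent\emph{Choosing the basis.}
Fix one consistent vector $u^*$, chosen from the answers alone. Start with $D\coloneqq B$, so that $\vol_D(u^*)=1$. While exchanging one member of $D$ for another member of $G$ more than doubles $\vol_D(u^*)$, make such an exchange. Volumes are at most $d!\,K^d$, so this stops after $O(sd\log d)$ exchanges. Let $\nu\coloneqq\vol_D(u^*)\ge1$ be the final volume.

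Let $u$ be consistent, let $b\in D$ and $g\in G\setminus D$, and let $E$ be obtained from $D$ by exchanging $b$ for $g$. By~\eqref{eq:volumes},
\[
\vol_D(u)\;\ge\;\frac{\nu-0.03}{1.03}\;\ge\;0.94\,\nu
\qquad\text{and}\qquad
\vol_E(u)\;\le\;2.06\,\nu+0.03\;\le\;2.09\,\nu .
\]
In particular, $D$ is a basis of $\spn G$. By Cramer's rule, the coordinate of $g/g(u)$ on $b/b(u)$ in the normalized basis $D$ has absolute value $\vol_E(u)/\vol_D(u)<3$. The members of $D$ are $1$-covered, so $D$ $3$-covers all of $G$ at $u$.
\end{proof}

\subsection{From a sample to most of the arrangement}

For $u,v\in\R^d$, define the \emph{range}
\[
\mathcal R(u,v)\;\coloneqq\;\{h\in\R^d:\ |h(u)|<|h(v)|\}.
\]
Let $H\subseteq\R^d$ be a set of $m$ vectors. Call $S\subseteq H$ a \emph{net} for $H$ if every range that is disjoint from $S$ contains at most $m/16$ members of $H$.

\begin{lemma}[Small nets]\label{lem:net}
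There is an absolute constant $C$ such that, for every finite nonempty $H\subseteq\R^d$, a sample of $Cd$ independent uniform draws from $H$ is a net with probability at least $1/2$. In particular, $H$ has a net of size at most $Cd$.
\end{lemma}

\begin{proof}
We have $h\in\mathcal R(u,v)$ if and only if $h(v-u)\,h(v+u)>0$. Hence the intersection of $\mathcal R(u,v)$ with a set of $k$ vectors is determined by the two sign patterns of $v-u$ and $v+u$ on that set. For $k\ge d$, a set of $k$ vectors in $\R^d$ has at most $\sum_{j\le d}\binom kj2^j\le(2ek/d)^d$ sign patterns; see, e.g.,~\cite[Section~2]{KLM19}. A shattered set of size $k\ge d$ therefore satisfies $2^k\le(2ek/d)^{2d}$, which forces $k=O(d)$. So the ranges have VC-dimension $O(d)$.

The $\varepsilon$-net theorem~\cite{HW,BEHW} states that, for ranges of VC-dimension $\Delta$, a sample of $O((\Delta/\varepsilon)\log(1/\varepsilon))$ independent uniform draws meets every range containing more than an $\varepsilon$ fraction of the ground set, with probability at least $1/2$. Apply it with $\varepsilon=1/16$.
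\end{proof}

The next lemma is the reason that one net serves every input.

\begin{lemma}[A basis for the net covers most forms]\label{lem:most}
Let $S$ be a net for a set $H$ of $m$ vectors, and suppose that the sign of every member of $S$ has been queried. Let
\[
V\coloneqq\{v\in\R^d:\ h(v)=0\text{ for all }h\in S\text{ with }h(w)=0\},
\]
and let $G$ be the list of positive forms $(\sign h(w))\,h$ for $h\in S$ with $h(w)\ne0$. Suppose that $D\subseteq G$ is a basis of $\spn G$ that $3$-covers every member of $G$ at $w$. Then $D$ $3d$-covers at $w$ all but at most $3m/16$ members of $H$.
\end{lemma}

\begin{proof}
We first count the members of $H$ outside $\spn D$. Let $V'$ be the subspace of $V$ on which every member of $D$ vanishes. A form lies outside $\spn D$ exactly when it does not vanish identically on $V'$. Choose $v\in V'$ outside the kernels of the finitely many such members of $H$, and scale $v$ so that all of them lie in $\mathcal R(w,v)$. Every member of $S$ vanishes at $v$, so this range is disjoint from $S$. Hence at most $m/16$ members of $H$ lie outside $\spn D$.

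Now let $X$ be the set of $h\in H$ that lie in $\spn D$ and satisfy $t_D(h,w)>3d\,|h(w)|$. Below, the coordinates $c_b(h)$ refer to $D$. Since $D$ is linearly independent on $V$, for every $\xi\in\{-1,1\}^D$ we can choose $v_\xi\in V$ with
\[
b(v_\xi)\;=\;\frac{\xi_b\,b(w)}{3d}\qquad\text{for all }b\in D .
\]
For $g\in G$, the covering assumption gives
\[
|g(v_\xi)|\;\le\;\frac1{3d}\sum_{b\in D}|c_b(g)|\,b(w)\;\le\;g(w).
\]
The remaining members of $S$ vanish at $v_\xi$. Thus $\mathcal R(w,v_\xi)$ is disjoint from $S$, and it contains at most $m/16$ members of $H$ for every $\xi$.

Fix $h\in X$, and let $b\in D$ attain its largest term at $w$. Flipping $\xi_b$ changes $h(v_\xi)$ by $2t_D(h,w)/(3d)$ in absolute value. So for at least half of the sign vectors $\xi$,
\[
|h(v_\xi)|\;\ge\;\frac{t_D(h,w)}{3d}\;>\;|h(w)|,
\]
that is, $h\in\mathcal R(w,v_\xi)$. Averaging over $\xi$ gives $|X|/2\le m/16$. The total number of exceptions is therefore at most $m/16+m/8=3m/16$.
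\end{proof}

\section{Inferring signs from a basis}\label{sec:infer}

Throughout this section, $D$ is a nonempty linearly independent list of positive forms, and the coordinates $c_b(h)$ refer to $D$. The \emph{support} of $h\in\spn D$ is the set of $b\in D$ with $c_b(h)\ne0$.

\subsection{Balancing the basis}

The following lemma makes no queries. It rescales a subset of the basis so that each of its elements carries the largest coefficient of $q$ forms.

\begin{lemma}[Balanced scaling]\label{lem:balance}
Let $q\ge1$ be an integer, and let $U$ be a list of at least $q|D|$ nonzero forms in $\spn D$. There are a nonempty set $A\subseteq D$, numbers $y_b>0$ for $b\in A$, and pairwise disjoint sublists $U_b\subseteq U$ for $b\in A$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item Each $U_b$ has exactly $q$ members, and their supports are contained in $A$.
\item If $h\in U_b$, then $|c_{b'}(h)|\,y_{b'}\le|c_b(h)|\,y_b$ for all $b'\in A$.
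\end{enumerate}
\end{lemma}

\begin{proof}
Call a nonempty set $A\subseteq D$ \emph{dense} if at least $q|A|$ members of $U$ have support contained in $A$. The set $D$ is dense, so we can fix an inclusionwise-minimal dense set $A$. An \emph{assignment} is a choice of pairwise disjoint sublists $U_b$ satisfying~(i) such that $c_b(h)\ne0$ for every $h\in U_b$.

Let $A'\subseteq A$ be nonempty. At most $q|A\setminus A'|$ members of $U$ have support contained in $A\setminus A'$. This follows from minimality when $A'\ne A$, and from the forms being nonzero when $A'=A$. Hence at least $q|A'|$ members of $U$ have a support that is contained in $A$ and meets $A'$. By Hall's theorem, applied with $q$ copies of each $b\in A$, an assignment exists. Choose one that maximizes
\[
\prod_{b\in A}\ \prod_{h\in U_b}|c_b(h)| .
\]

Form a directed multigraph on $A$. For each $h\in U_b$ and each $b'\ne b$ in the support of $h$, include an arc from $b$ to $b'$ of weight $|c_b(h)|/|c_{b'}(h)|$. Define the weight of a walk to be the product of the weights of its arcs. If a simple cycle had weight less than $1$, then moving the form of each of its arcs from $U_b$ to $U_{b'}$ would give an assignment with a larger product. So every closed walk has weight at least $1$.

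We can therefore define $y_b$ as the minimum weight of a walk that ends at $b$, where the empty walk has weight $1$. The minimum is attained by a simple path, so $y_b>0$. Extending a walk by one arc gives $y_{b'}\le y_b\,|c_b(h)|/|c_{b'}(h)|$, which proves~(ii) when $b'\ne b$ lies in the support of $h$. The other cases of~(ii) are trivial.
\end{proof}

\subsection{Evaluating the largest terms}

We now extract the basis elements with the largest rescaled values. The algorithm does not know in advance how many it will extract, but its cost is proportional to the number of forms that it handles.

\begin{lemma}[One extraction step]\label{lem:extract}
Let $A$, $(y_b)_{b\in A}$, and $(U_b)_{b\in A}$ be as in Lemma~\ref{lem:balance}. We can find a nonempty set $T\subseteq A$ using $O(|T|\log d)$ queries such that the following holds afterwards. If $b\in T$, $h\in U_b$, and $D$ $3d$-covers $h$ at $w$, then the sign of $h$ is inferred.
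\end{lemma}

\begin{proof}
Let $\eta\coloneqq1/(24d^2)$. Define the positive forms $z_b\coloneqq b/y_b$ for $b\in A$, and let $\sigma_0\coloneqq\sum_{b\in A}z_b$. For $j=1,2,\ldots$, do the following.
\begin{enumerate}[nosep]
\item Apply Lemma~\ref{lem:heavy} to the forms $z_b$ with $b\in A\setminus\{b_1,\ldots,b_{j-1}\}$, whose sum is $\sigma_{j-1}$. Let $b_j$ be the selected element, and set $\sigma_j\coloneqq\sigma_{j-1}-z_{b_j}$.
\item Measure $z_{b_j}/\sigma_0$ with accuracy $\eta$.
\item Query $\sigma_j-\eta\,\sigma_{j-1}$, and stop if $\sigma_j(w)\le\eta\,\sigma_{j-1}(w)$.
\end{enumerate}
The procedure stops at some index $k\le|A|$, since $\sigma_{|A|}=0$. Let $T\coloneqq\{b_1,\ldots,b_k\}$.

In iteration $j$, all earlier stopping tests have failed. So after the first step, every consistent vector satisfies
\[
\sigma_0\;\ge\;z_{b_j}\;\ge\;\frac{\sigma_{j-1}}{2d}\;\ge\;\frac{\eta^{d}}{2d}\,\sigma_0 .
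\]
The measurement is therefore valid, and it costs $O(\log d)$ queries. The total cost is $O(k\log d)$.

Fix $b=b_j\in T$ and $h\in U_b$. For every consistent $u$,
\[
\sigma_k(u)\;\le\;\eta\,\sigma_{k-1}(u)\;\le\;\eta\,\sigma_{j-1}(u)\;\le\;2d\eta\,z_b(u).
\]
By Lemma~\ref{lem:balance}(ii), the terms of $h$ outside $T$ therefore satisfy
\begin{equation}\label{eq:tail}
\sum_{b'\in A\setminus T}|c_{b'}(h)|\,b'(u)
\;\le\;|c_b(h)|\,y_b\,\sigma_k(u)
\;\le\;2d\eta\,|c_b(h)|\,b(u).
\end{equation}

Now suppose that $D$ $3d$-covers $h$ at $w$. Let $t\coloneqq t_D(h,w)$, which is positive because $h$ is nonzero. Take any consistent $u$, and rescale it so that $\sigma_0(u)=\sigma_0(w)$. This does not change $\sign h(u)$. The measurements give $|b'(u)-b'(w)|\le\eta\,b'(w)$ for every $b'\in T$. Hence the terms in $T$ contribute at most $d\eta t$ to $|h(u)-h(w)|$. By~\eqref{eq:tail}, the other terms total at most $2d\eta t$ at $w$ and at most $2d\eta(1+\eta)t\le4d\eta t$ at $u$. The support of $h$ is contained in $A$, so
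\[
|h(u)-h(w)|\;\le\;7d\eta\,t\;=\;\frac{7t}{24d}\;<\;\frac{t}{3d}\;\le\;|h(w)| .
\]
Thus $h(u)$ and $h(w)$ have the same sign.
\end{proof}

\section{The decision tree}\label{sec:tree}

\subsection{One round}

Algorithm~\ref{alg:round} combines the results above. Its input $H$ is the set of vectors whose signs are still unknown.

\begin{algorithm}[H]
\caption{One round of point location}\label{alg:round}
\begin{algorithmic}[1]
\Require A set $H\subseteq\R^d$ of $m\ge8d$ vectors, and a subset $S\subseteq H$ with $|S|\le Cd$.
\State Query the sign of every $h\in S$, and define $V$ and $G$ as in Lemma~\ref{lem:most}
\State Find a basis $D\subseteq G$ using Lemma~\ref{lem:constant} \Comment{If $G$ is empty, then so is $D$}
\State $U\gets\{h\in H:\ \text{the restriction of $h$ to $V$ is nonzero and lies in }\spn D\}$
\State $q\gets\lfloor m/(4d)\rfloor$
\While{$|U|\ge m/4$}
  \State Compute $A$, $(y_b)_{b\in A}$, and $(U_b)_{b\in A}$ for $U$ and $q$ using Lemma~\ref{lem:balance}
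  \State Find $T\subseteq A$ using Lemma~\ref{lem:extract}
  \State $U\gets U\setminus\bigcup_{b\in T}U_b$
\EndWhile
\State Record every inferred sign, and \Return the members of $H$ whose signs are not inferred
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Halving the unknown signs]\label{lem:round}
Algorithm~\ref{alg:round} makes $O(d\log d)$ queries, and every sign that it records is correct. If $S$ is a net for $H$, then for every input $w$ it returns at most $m/2$ vectors.
\end{lemma}

\begin{proof}
The recorded signs are correct because $w$ is consistent. After the first line, every consistent vector lies in $V$ and every member of $G$ is positive, as required in Sections~\ref{sec:basis} and~\ref{sec:infer}. Since $|S|=O(d)$, the first two lines make $O(d\log d)$ queries.

Since $m\ge8d$, we have $q\ge m/(8d)\ge1$. At the start of each iteration of the loop, $U$ is nonempty and hence so is $D$. Also, $|U|\ge m/4\ge qd\ge q|D|$, so Lemma~\ref{lem:balance} applies. An iteration makes $O(|T|\log d)$ queries and removes $q|T|$ vectors from $U$. The sizes $|T|$ therefore sum to at most $m/q\le8d$, and the loop makes $O(d\log d)$ queries.

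Suppose that $S$ is a net. By Lemma~\ref{lem:most}, all but at most $3m/16$ members of $H$ are $3d$-covered by $D$ at $w$. Consider such a member $h$. If $h$ vanishes on $V$, then its sign is inferred to be $0$. Otherwise, $h$ initially belongs to $U$. If it is later removed, then its sign is inferred by Lemma~\ref{lem:extract}. Fewer than $m/4$ vectors are never removed, so the algorithm returns at most $3m/16+m/4<m/2$ vectors.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By Lemma~\ref{lem:net}, we can fix in advance a net of size at most $Cd$ for every nonempty subset of $H$. While at least $8d$ signs are unknown, run Algorithm~\ref{alg:round} on the corresponding vectors, using their fixed net. Then query the fewer than $8d$ remaining signs directly.

Every choice made by this procedure depends only on $H$ and on earlier answers, so it is a deterministic linear decision tree. By Lemma~\ref{lem:round}, its output is correct, and each round at least halves the number of unknown signs. There are therefore at most $\log(n/d)$ rounds, each making $O(d\log d)$ queries. Since $\log(n/d)\ge1$, the last $8d$ queries do not affect the bound.
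\end{proof}

For comparison, we record the standard lower bound.

\begin{lemma}[Counting lower bound]\label{lem:lower}
Let $n\ge2d$, and let $H\subseteq\R^d$ be a set of $n$ vectors, every $d$ of which are linearly independent. Every linear decision tree that solves point location for $H$ has depth at least $(d-1)\log_3(n/d)$.
\end{lemma}

\begin{proof}
The arrangement has $2\sum_{i=0}^{d-1}\binom{n-1}{i}$ cells of full dimension~\cite{Cover}. This number is at least $\binom{n-1}{d-1}\ge(n/d)^{d-1}$. Different cells require different leaves, and each query has three possible answers.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:time}}

\begin{proof}
Run the same procedure, but in each round obtain $S$ from $Cd$ independent uniform draws from the vectors whose signs are unknown. By Lemma~\ref{lem:round}, the output is always correct. By Lemma~\ref{lem:net}, each round halves the number of unknown signs with probability at least $1/2$. Hence the expected number of rounds is $O(\log(n/d))$.

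It remains to implement a round in polynomial time. The subspace $V$ and all coordinates $c_b(h)$ are obtained from the original vectors by exact linear algebra, so they have polynomial encoding length. The same holds for all constants and search thresholds, whose exponents are polynomial in $d$. It also holds for the numbers $y_b$, which are products of at most $d$ ratios of coordinates.

The consistent vectors are thus described by $O(d\log d)$ rational equations and strict inequalities of polynomial encoding length. Linear programming finds the vector $u^*$ in Lemma~\ref{lem:constant} and decides whether a sign is inferred. The proof of that lemma makes only polynomially many exchanges.

In Lemma~\ref{lem:balance}, any dense set that admits an assignment is sufficient. Start with $A=D$ and look for an assignment by bipartite matching. If there is none, then we obtain a nonempty $A'\subseteq A$ that violates Hall's condition. Since $A$ is dense, $A'\ne A$, and $A\setminus A'$ is again dense. We replace $A$ by $A\setminus A'$ and repeat, at most $d$ times. Finally, we find an optimal assignment and the numbers $y_b$ using shortest augmenting paths and the Bellman--Ford algorithm~\cite{Schrijver}, with multiplication in place of addition. Every intermediate value is a product of polynomially many coordinates and their inverses, so these computations also take polynomial time.
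\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:sort}]
Let $H\coloneqq\{p-p':p,p'\in\mathcal P\}$, so that $|H|\le|\mathcal P|^2$. The signs of the members of $H$ at $w$ are the outcomes of all the comparisons. Apply Theorem~\ref{thm:main} with $n\coloneqq\max\{2d,|\mathcal P|^2\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:learn}]
Homogeneous halfspaces have VC-dimension $d$. By~\cite{BEHW}, there is a sample size
\[
n\;=\;O\bigl(\varepsilon^{-1}\bigl(d\log(1/\varepsilon)+\log(1/\delta)\bigr)\bigr)
\]
such that, with probability at least $1-\delta$, every homogeneous halfspace that agrees with the labels of $n$ independent samples has error at most $\varepsilon$. We may assume that $n\ge2d$.

Draw $n$ unlabeled samples and let $H$ be the set of these samples. The two membership queries $a$ and $-a$ determine $\sign\langle a,w\rangle$. By Theorem~\ref{thm:main}, we can therefore label all of $H$ using $O(d\log d\log(n/d))$ membership queries. Output any homogeneous halfspace that agrees with these labels. The result follows because $\log(n/d)=O(\log(1/\varepsilon)+\log\log(1/\delta))$.
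\end{proof}

\section{Discussion}\label{sec:discussion}

We end with three questions about arbitrary real arrangements.

\begin{enumerate}
\item \textbf{The remaining logarithm.}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:lower}, the worst-case depth lies between $\Omega(d\log(n/d))$ and $O(d\log d\log(n/d))$. Which bound is closer to the truth? The factor $\log d$ in our analysis is the cost of a single binary search. These searches also reveal information that the output does not contain, such as which term of a form is largest in a temporary basis. We do not know how to avoid paying for this information in every round, even with randomization.

\item \textbf{Simpler queries.}
Each of our queries is a linear combination of at most $d+1$ members of $H$. The generalized comparisons of Kane, Lovett, and Moran~\cite{KLM18} combine only two. Is near-linear depth in $d$ possible with those queries? Our pivoting step depends on Lemma~\ref{lem:heavy}, which compares long sums.

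\item \textbf{Deterministic polynomial time.}
The algorithm in Theorem~\ref{thm:time} uses randomness only to choose the nets. Can a deterministic algorithm attain the same query bound in time polynomial in the encoding length of $H$, when $d$ is part of the input?
\end{enumerate}

\end{document}
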